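\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\tor}{{\mathfrak t}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

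\title[Hermitian Einstein $4$-orbifolds]{Hermitian Einstein $4$-orbifolds\\
and weighted K\"ahler--Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Hermitian Einstein metrics of positive scalar curvature on a
compact $4$-orbifold are equivalent, by an explicit pointwise formula, to
weighted K\"ahler--Ricci solitons for one universal algebraic weight. This
settles their existence and uniqueness problem. A complex orbifold surface
carries at most one such metric up to scale and automorphisms. It carries one
if and only if it is del Pezzo, an explicit volume function of at most two
variables attains its minimum, and it is weighted K-polystable at the
minimizer. In the toric case the last condition is automatic. We obtain
non-K\"ahler Einstein orbifolds with any positive second Betti number, and
continuous families of non-toric examples. The Page and Chen--LeBrun--Weber
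metrics are recovered from a real Monge--Amp\`ere equation.
\end{abstract}

\maketitle

\section*{Introduction}

Apostolov and Calderbank~\cite{AC} related two kinds of special K\"ahler
metric in real dimension $4$, namely Calabi's extremal metrics and the
conformally Einstein--Maxwell metrics, and cast the existence question for
both as a weighted Calabi problem. The two theories meet when the Maxwell
field vanishes. Indeed, Derdzi\'nski~\cite{Der} showed that if $g$ is K\"ahler
and $h=z^{-2}g$ is Einstein, then $g$ is extremal and its scalar curvature is
a constant multiple of $z$. The purpose of this paper is to solve the
existence and uniqueness problem for these Einstein metrics on compact
orbifolds.

On smooth surfaces the answer is known. By LeBrun~\cite{LeB97,LeB12}, the only
compact non-K\"ahler Hermitian Einstein $4$-manifolds are given by the Page
metric~\cite{Page} and by the metric which Chen, LeBrun and Weber~\cite{CLW}
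constructed through a bubbling analysis of extremal metrics. Orbifolds are far
more plentiful. There are explicit non-K\"ahler examples on weighted projective
planes~\cite{Der,DG} and on ambitoric orbifolds~\cite{ACG}, all with
$b_2\leq2$, and LeBrun and Ozuch~\cite{LO} have studied when a Hermitian
Einstein orbifold is a limit of smooth Einstein manifolds. To our knowledge,
however, no general existence or uniqueness theorem was available. The recent
Yau--Tian--Donaldson theorems for extremal and weighted extremal
metrics~\cite{BJ,JP,Tru} do not provide one. The K\"ahler class of $g$ is one
of the unknowns, and the stability of a general class is hard to decide even
for a polygon~\cite{DM}.

We show that the problem is really one about the anticanonical class. The
function $\psi(z)=z^2-1/z$ is an increasing diffeomorphism from $(0,\infty)$
to $\R$. Writing $p=\psi(z)$, we regard $z$ and
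\begin{equation}\label{eq:weights}
\Theta=\frac1{2z^3+1},\qquad v=\frac{z^4}{(2z^3+1)^3},\qquad
a=\Bigl(2z^2+\frac1z\Bigr)^2
\end{equation}
as smooth positive functions of $p\in\R$. Throughout, $d^cf=-df\circ J$,
$\Delta$ is the nonnegative laplacian, and $\rho$ is the Ricci form. Orbifolds
are connected and effective, and may be singular along curves.

\begin{defn}\label{d:soliton}
A \emph{$v$-soliton} is a K\"ahler structure $(\hat g,\hat J,\hat\omega)$
together with a Killing potential $p$, such that
\begin{equation}\label{eq:soliton}
\hat\rho-\hat\omega=\tfrac12dd^c\log v(p),\qquad
\Delta p-\ip{d\log v(p),dp}=2p.
\end{equation}
We write $K=\hat J\grad_{\hat g}p$ for the corresponding Killing field.
\end{defn}

Contracting the first equation with $K$ shows that the second holds up to an
additive constant, so the second is only a normalization. These are weighted
K\"ahler--Ricci solitons in the sense of~\cite{BWN,HL}, for the particular
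weight~\eqref{eq:weights}.

\begin{thm}\label{thm:main}
Let $M$ be a compact $4$-orbifold. Every $v$-soliton $(\hat g,\hat J,p)$ on
$M$ satisfies $|K|^2<a(p)$, and the metric
\begin{equation}\label{eq:h}
h=\frac{v}{z^2}\Bigl((a-|K|^2)\,\hat g
+\frac{2a-|K|^2}{a-|K|^2}\,K^\flat\otimes K^\flat\Bigr),
\end{equation}
where $|K|$ and $K^\flat$ are taken with respect to $\hat g$, satisfies
$\Ric(h)=3h$. It is Hermitian for a canonically defined complex structure $J$,
and $(M,J)$ is biholomorphic to $(M,\hat J)$. This construction is a
bijection, natural under diffeomorphisms, from $v$-solitons to Hermitian
structures $(h,J)$ with $\Ric(h)=3h$. The structure $(h,J)$ is K\"ahler if and
only if $p\equiv0$.
\end{thm}

Thus the fourth order problem for $g$, in an unknown class, becomes a
Monge--Amp\`ere equation in $2\pi c_1(M)$. It remains to identify $K$. Let
$(M,J)$ be a \emph{del Pezzo orbifold}, i.e., a compact complex orbifold
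surface with $c_1>0$. Fix a maximal compact torus $\T\leq\Aut(M,J)$ with Lie
algebra $\tor$, and a $\T$-invariant K\"ahler form $\omega_0\in2\pi c_1(M)$.
Write $\rho_0-\omega_0=\frac12dd^cF_0$, and normalize the momentum map $\mu$
by $\int_M\mu\,e^{F_0}\omega_0^2=0$. The Duistermaat--Heckman measure of $\mu$
does not depend on $\omega_0$, and hence neither does the function
\begin{equation}\label{eq:V}
\cV\colon\tor\to\R,\qquad
\cV(\xi)=\frac13\int_M\Theta(\ip{\xi,\mu})\,\frac{\omega_0^2}{2}.
\end{equation}

\begin{thm}\label{thm:YTD}
A compact complex orbifold surface $(M,J)$ admits a Hermitian Einstein metric
of positive scalar curvature if and only if
\begin{enumerate}
\item[(i)] $(M,J)$ is del Pezzo,
\item[(ii)] $\cV$ attains its infimum, at $\xi$ say, and
\item[(iii)] $(M,J)$ is K-polystable for the weight $v(\ip{\xi,\cdot})$.
\end{enumerate}
In this case $\xi$ is the only critical point of $\cV$, and the metric is
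unique up to scale and $\Aut(M,J)$. It is K\"ahler if and only if $\xi=0$, and
if $\Ric(h)=3h$ then $\Vol(h)=\cV(\xi)$.
\end{thm}

The stability condition is recalled in Section~\ref{s:existence}. It involves
only $\T$-equivariant special test configurations, and can be checked by hand
in examples. For toric orbifolds it disappears. Recall that these have an
anticanonical polygon $P=\{x\in\R^2:\ip{u_j,x}+1\geq0\}$, where the $u_j$ are
the lattice vectors labelling the rays of the fan.

\begin{thm}\label{thm:toric}
A toric del Pezzo orbifold admits a Hermitian Einstein metric of positive
scalar curvature if and only if $\xi\mapsto\int_P\Theta(\ip{\xi,x})\,dx$
attains its infimum. This holds whenever each line through the origin leaves
at least one third of the area of $P$ on either side. For every $b\geq1$,
infinitely many toric del Pezzo orbifolds with isolated singularities and
$b_2=b$ carry a non-K\"ahler Hermitian Einstein metric.
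\end{thm}

The area condition is evident for the one and two point blow-ups of $\C P^2$,
so we obtain in passing a new construction of the Chen--LeBrun--Weber metric.
In contrast with the smooth case, non-K\"ahler examples need be neither toric
nor rigid.

\begin{thm}\label{thm:nontoric}
Let $m>n\geq1$, and let $f$ be a binary form of degree $m+n$ with distinct
roots. Then the orbifold
\[
M_f=\{x_0x_1=f(y_0,y_1)\}\subset\C P(m,n,1,1),
\]
which has $b_2=m+n$, carries a non-K\"ahler Hermitian metric $h$ with
\[
\Ric(h)=3h,\qquad \Vol(h)=\frac{8\pi^2}{3}\,\frac{m+n}{m^2+mn+n^2}.
\]
The isometry group of $h$ has rank one. As $f$ varies, these metrics realize
$m+n-3$ complex moduli.
\end{thm}

Several ingredients have a history. The form $\hat\omega$ is the positive
representative of $2\pi c_1$ found by LeBrun~\cite{LeB97}. The reduction of the
Einstein equation to a Toda type equation in the coordinates of~\cite{LeB91}
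is also known; see~\cite{Tod,LL}. The new step is to change the complex
structure by an explicit flow, after which $\hat\omega$ solves a soliton
equation. The bound on $|K|$ which makes this step reversible is a comparison
with a one-dimensional model, in the spirit of Kr\"oger~\cite{Kro}. The role of
$\cV$ is modelled on the volume minimization principles of~\cite{TZ,MSY,FO},
although here $\Theta$ is not convex and uniqueness needs a different argument.
For the solitons themselves we rely on~\cite{BB,BWN,BLXZ,HL}.

Section~\ref{s:local} gives the local correspondence, and
Section~\ref{s:global} proves Theorem~\ref{thm:main}. In
Section~\ref{s:volume} we show that $\cV$ has at most one critical point.
Theorem~\ref{thm:YTD} is proved in Section~\ref{s:existence}, and
Theorems~\ref{thm:toric} and~\ref{thm:nontoric} in Section~\ref{s:examples}.

\section{The local correspondence}\label{s:local}

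Primes on $\psi$ denote derivatives in $z$, and primes on $z,\Theta,v$ denote
derivatives in $p$. We have $z^2\psi''=2\psi$, $a=z^2\psi'^2$ and
$v=1/(z^2\psi'^3)$. Consequently
\begin{equation}\label{eq:ids}
z'=\frac1{\psi'}=av=z^2\Theta,\qquad z''=-2pv,\qquad
zz'=\frac{1-\Theta}2,\qquad \Theta'=-6v.
\end{equation}

\subsection{Conformally K\"ahler Einstein metrics}
We need the following form of results of~\cite{Der,LeB97}.

\begin{lemma}\label{l:einstein}
Let $(g,J,\omega)$ be a connected K\"ahler surface and $z$ a positive function.
Then $h=z^{-2}g$ satisfies $\Ric(h)=3h$ if and only if $z$ is a Killing
potential and, for some constant $c$ and $\psi_c(z)=cz^2-1/z$,
\begin{align}
\tfrac12\Delta z+z^{-1}|dz|^2&=\psi_c(z),\label{eq:E1}\\
\rho+dd^c\log z&=\psi_c'(z)\,\omega
+z^{-2}\bigl(|dz|^2\omega-dz\wedge d^cz\bigr).\label{eq:E2}
\end{align}
In this case $\Scal(g)=12cz$.
\end{lemma}

\begin{proof}
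The conformal change formula is
\[
\Ric(h)=\Ric(g)+2z^{-1}\nabla dz-\bigl(z^{-1}\Delta z+3z^{-2}|dz|^2\bigr)g.
\]
If $h$ is Einstein then $\nabla dz$ is $J$-invariant, so $K=J\grad z$ is a
holomorphic Killing field. Assuming this, and writing $q$ for the left hand
side of~\eqref{eq:E1}, the equation $\Ric(h)=3h$ reads
\begin{equation}\label{eq:E0}
\rho+dd^c\log z=\bigl(3z^{-2}+2z^{-1}q\bigr)\omega
+z^{-2}\bigl(|dz|^2\omega-dz\wedge d^cz\bigr).
\end{equation}
Now $\iota_K\omega=-dz$, $\iota_K\rho=-\frac12d\Delta z$ and
$\iota_Kdd^c\log z=-d(z^{-1}|dz|^2)$, while $K$ annihilates the last term
of~\eqref{eq:E0}. Hence $dq=(3z^{-2}+2z^{-1}q)\,dz$, which says that
$z^{-2}q+z^{-3}$ is a constant $c$. This is~\eqref{eq:E1}.
Given~\eqref{eq:E1}, equations~\eqref{eq:E0} and~\eqref{eq:E2} coincide. The
trace of~\eqref{eq:E2} gives the scalar curvature.
\end{proof}

\subsection{The transformation}
Let $z$ be a Killing potential on a K\"ahler surface. Where $K\neq0$, we may
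write locally~\cite{LeB91}
\begin{equation}\label{eq:ansatz}
g=\sigma(dx^2+dy^2)+W\,dz^2+W^{-1}\theta^2,\qquad
\omega=\sigma\,dx\wedge dy+dz\wedge\theta.
\end{equation}
Here $\sigma$ and $W=|K|^{-2}$ are positive functions of $(x,y,z)$, the form
$\theta$ is invariant with $\theta(K)=1$, and the $(1,0)$-forms are spanned by
$dx+i\,dy$ and $W\,dz+i\theta$. A structure of this shape is K\"ahler if and
only if
\begin{equation}\label{eq:dtheta}
d\theta=W_x\,dy\wedge dz+W_y\,dz\wedge dx+\sigma_z\,dx\wedge dy.
\end{equation}
With $u=\log(\sigma/W)$ and any function $f(x,y,z)$, we then have
\begin{equation}\label{eq:formulae}
\rho=-\tfrac12dd^cu,\qquad \Delta z=-u_z/W,\qquad
d^cf=f_x\,dy-f_y\,dx+W^{-1}f_z\,\theta.
\end{equation}

We define a second structure $(\hat g,\hat J,\hat\omega)$ of the
shape~\eqref{eq:ansatz}. It has the same $x,y,\theta$, but $z,W,\sigma$ are
replaced by
\begin{equation}\label{eq:transform}
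p=\psi(z),\qquad \hat W=\frac W{\psi'}+\frac1a,\qquad
\hat\sigma=\psi'\sigma+\frac{\sigma}{z^2W}.
\end{equation}
This is a bijection from positive triples $(z,W,\sigma)$ to triples
$(p,\hat W,\hat\sigma)$ with $\hat W>1/a$ and $\hat\sigma>0$. Its inverse is
\begin{equation}\label{eq:inverse}
W=\psi'\,(\hat W-1/a),\qquad \sigma=v\,(a-1/\hat W)\,\hat\sigma.
\end{equation}

\begin{prop}\label{p:local}
The structure $(g,J,\omega)$ is K\"ahler and
satisfies~\eqref{eq:E1}--\eqref{eq:E2} with $c=1$ if and only if
$(\hat g,\hat J,p)$ is a $v$-soliton.
\end{prop}

\begin{proof}
Put $w=\log(\sigma/(z^2W))$ and $\hat w=\log(v\hat\sigma/\hat W)$, and write
$\hat d^c$ for the operator defined by $\hat J$. Since
$\hat\sigma=\psi'\sigma+e^w$, the right hand side of~\eqref{eq:E2} is
$\hat\omega$. Hence, by~\eqref{eq:formulae}, the first set of conditions
consists of~\eqref{eq:dtheta} and
\begin{equation}\label{eq:Eloc}
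w_z=-2\psi W,\qquad -\tfrac12dd^cw=\hat\omega.
\end{equation}
The second consists of the hatted version of~\eqref{eq:dtheta} and
\begin{equation}\label{eq:Sloc}
\hat w_p=-2p\hat W,\qquad -\tfrac12d\hat d^c\hat w=\hat\omega.
\end{equation}

By~\eqref{eq:transform}, $\hat\sigma=e^w(z^2\psi'W+1)$ and
$\hat W=(z^2\psi'W+1)/a$. Thus $\hat w=w+\log(av)=w-\log\psi'$. As
$\psi''/\psi'^2=2p/a$, we obtain
\[
\hat w_p+2p\hat W=(w_z+2\psi W)/\psi'.
\]
So the first equations of~\eqref{eq:Eloc} and~\eqref{eq:Sloc} are equivalent.
Assume that they hold. Then
\[
\hat\sigma_p=\sigma_z+\frac{\psi''\sigma+e^ww_z}{\psi'}
=\sigma_z+\frac{(z^2\psi''-2\psi)\,e^wW}{\psi'}=\sigma_z.
\]
Also $\hat W_x\,dp=W_x\,dz$ and $\hat W_y\,dp=W_y\,dz$. Hence the two versions
of~\eqref{eq:dtheta} are the same equation. Finally,
\[
d^cw=w_x\,dy-w_y\,dx-2p\,\theta=\hat d^c\hat w,
\]
so the remaining equations are also the same.
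\end{proof}

Substituting~\eqref{eq:inverse} into~\eqref{eq:ansatz} gives
formula~\eqref{eq:h} for $z^{-2}g$. It also gives, with the right hand side
computed using $(\hat g,\hat J)$,
\begin{equation}\label{eq:omega}
\omega=v\,\bigl((a-|K|^2)\,\hat\omega+dp\wedge\hat d^cp\bigr).
\end{equation}

\begin{rem}
The proof only uses $z^2\psi''=2\psi$ and $\psi'>0$, with $a=z^2\psi'^2$ and
$v=1/(z^2\psi'^3)$. It therefore has local analogues for other values of $c$
and of the Einstein constant. For $c=0$ the metric $h$ is anti-self-dual and
$v=p^{-4}$. This is the weight which corresponds to transversally Einstein
metrics under the CR twist of~\cite{AC}, see~\cite{AJL}. That case should be
compared with the hyperk\"ahler/quaternion-K\"ahler
correspondence~\cite{Hay}.
\end{rem}

\section{The correspondence on compact orbifolds}\label{s:global}

\subsection{A gradient estimate}
The condition $\hat W>1/a$ is automatic in the compact case.

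\begin{prop}\label{p:gradient}
A $v$-soliton on a compact $4$-orbifold satisfies $|K|^2<a(p)$.
\end{prop}

\begin{proof}
Let $N=v|K|^2$ and $F=v(a-|K|^2)=z'(p)-N$. Where $K\neq0$, we have
$\hat W=v/N$ and $\hat\sigma=e^{\hat w}/N$. Using $\hat w_p=-2pv/N$ and
$z''=-2pv$, we find
\[
\hat W_x=\frac{vF_x}{N^2},\qquad \hat W_y=\frac{vF_y}{N^2},\qquad
\hat\sigma_p=\frac{e^{\hat w}(-2pv-N_p)}{N^2}=\frac{e^{\hat w}F_p}{N^2}.
\]
The exterior derivative of the hatted equation~\eqref{eq:dtheta} is therefore
\[
\Bigl(\frac{vF_x}{N^2}\Bigr)_x+\Bigl(\frac{vF_y}{N^2}\Bigr)_y
+\Bigl(\frac{e^{\hat w}F_p}{N^2}\Bigr)_p=0.
\]
This is a linear elliptic equation for $F$ without zeroth order term.

Suppose that $\min_MF\leq0$. Since $F=av>0$ at the zeros of $K$, the minimum is
attained only where $K\neq0$. By the strong maximum principle in uniformizing
charts, the set where it is attained is open. It is also closed, hence is all
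of $M$. This is absurd, because $K$ vanishes at a maximum of $p$.
\end{proof}

\subsection{The complex structures}
The next lemma is the familiar imaginary time flow of a function of the
momentum map.

\begin{lemma}\label{l:flow}
Let $q$ be a Killing potential on a compact K\"ahler $4$-orbifold $(M,g,J)$,
let $V=\grad q$, and let $\tau$ be a smooth function of one variable with
$1+\tau'(q)|dq|^2>0$. Then $\Phi(o)=\exp\bigl(\tau(q(o))V\bigr)(o)$ defines a
diffeomorphism of $M$, which commutes with the holomorphic isometries
preserving $q$. At the zeros of $V$ we have $\Phi^*J=J$. Elsewhere, in the
notation of~\eqref{eq:ansatz}, the $(1,0)$-forms of $\Phi^*J$ are spanned by
$dx+i\,dy$ and $(W+\tau'(q))\,dq+i\theta$.
\end{lemma}

\begin{proof}
The differential of $\Phi$ is $B=1+\tau'(q)\,V\otimes dq$ followed by the
differential of a holomorphic map, namely the flow of $V$ at a fixed time. As
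$\det B>0$, $\Phi$ is a local diffeomorphism, and $\Phi^*J=B^{-1}JB$. Applying
the transpose of $B$ to the $(1,0)$-forms of $J$ gives the stated description.
The map $\Phi$ fixes the zeros of $V$. On a nonconstant flow line
$\gamma$ it acts by $t\mapsto t+\tau(q(\gamma(t)))$, which has positive
derivative and bounded displacement. So $\Phi$ is bijective. Equivariance is
clear.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $(h,J)$ be Hermitian with $\Ric(h)=3h$. By the riemannian Goldberg--Sachs
theorem~\cite{AG}, which is a local statement, the exterior derivative of the
Lee form is anti-self-dual. Being exact on a compact orbifold, it vanishes.
Positive Ricci curvature gives $b_1(M)=0$, so the Lee form is exact. Hence
$h=z^{-2}g$ with $g$ K\"ahler, and $(g,z)$ is unique up to
$(g,z)\mapsto(t^2g,tz)$ with $t>0$.

Evaluating~\eqref{eq:E1} at a maximum of $z$ shows that $c>0$. There is
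therefore a unique choice of scale for which $c=1$. If $z$ is constant, then
$z=1$, and $(h,J)$ corresponds to the soliton $\hat g=3h$, $p=0$. Conversely, a
soliton with $K=0$ has $p=0$ and is K\"ahler--Einstein. We now assume
$K\not\equiv0$, so that $\{K\neq0\}$ is dense.

Set $p=\psi(z)$ and $\hat\omega=\rho+dd^c\log z$. Let $\hat J=\Phi^*J$, where
$\Phi$ is given by Lemma~\ref{l:flow} with $q=z$ and $\tau'=1/(2z^3+1)$. Since
$\tau'=\psi'/a$, on $\{K\neq0\}$ this is the
structure~\eqref{eq:transform}. At the zeros of $K$ we have $\hat J=J$ and
$\hat\omega=\psi'\omega$. Thus $(\hat J,\hat\omega)$ is a smooth K\"ahler
structure on $M$. By Proposition~\ref{p:local} and continuity, it is a
$v$-soliton.

Conversely, take a $v$-soliton. By Proposition~\ref{p:gradient},
Lemma~\ref{l:flow} applies to it with $q=p$ and $\tau'=-1/a$, and gives a
complex structure $J$ diffeomorphic to $\hat J$. Define $\omega$
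by~\eqref{eq:omega}. On $\{K\neq0\}$ this is the structure~\eqref{eq:inverse},
and at the zeros of $K$ we have $J=\hat J$ and $\omega=av\hat\omega$. By
Proposition~\ref{p:local}, Lemma~\ref{l:einstein} and continuity,
$(J,\omega)$ is K\"ahler and the metric~\eqref{eq:h} satisfies $\Ric(h)=3h$.

The two constructions are natural, and are mutually inverse on a dense set,
hence everywhere. Finally, $(h,J)$ is K\"ahler exactly when $z$ is constant.
\qed

\begin{lemma}\label{l:volume}
Under the correspondence,
$\Vol(h)=\frac13\int_M\Theta(p)\,\hat\omega^2/2$.
\end{lemma}

\begin{proof}
All integrals are taken against $\hat\omega^2/2$. The second equation
of~\eqref{eq:soliton} gives $\int f'(p)\,v|K|^2=2\int f(p)\,pv$ for any smooth
$f$. In particular $\int pv=0$. By~\eqref{eq:omega},
$\omega^2=z'(z'-v|K|^2)\,\hat\omega^2$. Taking $f=-z^{-3}/3$, we get
\[
\Vol(h)=\int z^{-4}z'\,(z'-v|K|^2)=\int\bigl(\Theta^2+\tfrac23z^{-3}pv\bigr).
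\]
The last integrand equals $\frac13\Theta-\frac43pv$.
\end{proof}

\section{Volume minimization}\label{s:volume}

\subsection{Polygons}
Let $P\subset\R^2$ be any compact convex polygon with the origin in its
interior, and put
\[
\cR(\xi)=\frac12\int_P\bigl(1-\Theta(\ip{\xi,x})\bigr)\,dx.
\]
By~\eqref{eq:ids}, $\xi$ is a critical point of $\cR$ if and only if
\begin{equation}\label{eq:barycentre}
\int_P x\,v(\ip{\xi,x})\,dx=0.
\end{equation}

\begin{prop}\label{p:polygon}
Any critical point of $\cR$ is a strict global maximum.
\end{prop}

\begin{proof}
Let $Q$ be a convex polygon with the same normal fan as $P$. Define a measure
$\lambda$ on $\partial Q$ by
$\int_{\partial Q}f\,d\lambda=\frac d{dt}\big|_{t=0^+}\int_{Q+tP}f$. For an
affine function $s$, set
\[
\cS(Q,s)=\int_{\partial Q}s\,d\lambda-3\int_Qs^2.
\]
This is strictly concave in $s$, and $\cS(tQ,s)=\cS(Q,t\,s(t\,\cdot))$ for
$t>0$. We first bound $\cR$ from above by $\cS$, and then show that the bound
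is attained at a critical point.

\smallskip\noindent\textbf{Step 1.}
Suppose that the linear part $\xi$ of $s$ is not constant on any edge. Let
$s_i$ be the value of $s$ at the $i$-th vertex of $Q$, and $p_i$ the value of
$\xi$ at the corresponding vertex of $P$. Let $e_i,e_i'$ be the edge vectors
issuing from this vertex. Two integrations by parts give, for $G\in C^2$,
\[
\int_QG''(s)=\sum_i\eps_iG(s_i),\qquad
\eps_i=\frac{|\det(e_i,e_i')|}{\ip{\xi,e_i}\ip{\xi,e_i'}}.
\]
The $\eps_i$ depend only on $\xi$ and the fan. They are positive at the two
vertices where $\xi$ is extremal, and negative at all the others.
Differentiating the formula along $Q+tP$ gives
$\int_{\partial Q}s\,d\lambda=\frac12\sum\eps_ip_is_i^2$. Since
$\sum\eps_is_i=0$, it follows that
\[
\cS(Q,s)=\sum_i\eps_iE(s_i,p_i),\qquad
E(s,p)=\tfrac12ps^2+s-\tfrac14s^4.
\]
We have $\partial_sE=s\,(p-\psi(s))$. So on $s>0$ the function $E(\cdot,p)$ is
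maximal at $s=z(p)$. The maximum value $E_*(p)$ has $E_*'=z^2/2$ and
$E_*''=(1-\Theta)/2$, whence $\cR(\xi)=\sum\eps_iE_*(p_i)$.

Let $z_-=z(\min_P\xi)$ and $z_+=z(\max_P\xi)$. If $s(Q)=[z_-,z_+]$, then the
terms of the two sums agree at the two extremal vertices. At the other vertices
$\eps_i<0$, and therefore $\cS(Q,s)\geq\cR(\xi)$.

For any $Q$ and any $\xi\neq0$, there are a unique $t>0$ and a unique affine
function with linear part $\xi$ whose range on $tQ$ is $[z_-,z_+]$. Rescaling
gives an affine function $s_\xi$ on $Q$, with linear part $t^2\xi$ and range
$[tz_-,tz_+]$. It depends continuously on $\xi$, and so
\begin{equation}\label{eq:duality}
\cR(\xi)\leq\cS(Q,s_\xi)\qquad\text{for all }\xi\neq0.
\end{equation}

\smallskip\noindent\textbf{Step 2.}
Let $\xi_0\neq0$ be a critical point. Choose linear coordinates $(p,y)$ with
$p=\ip{\xi_0,x}$ and area form $dp\wedge dy$, and orient $\partial P$
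positively. By~\eqref{eq:ids} and~\eqref{eq:barycentre},
\begin{equation}\label{eq:closing}
\oint_{\partial P}z'\,dy=-2\int_Ppv=0,\qquad
\oint_{\partial P}zz'\,y\,dy=3\int_Pyv=0.
\end{equation}
The first identity allows us to define a function $Y$ on $\partial P$ by
$dY=z'\,dy$. Since $d(z,Y)=z'\,d(p,y)$ with $z'>0$, the point $(z,Y)$ traces
the boundary of a convex polygon $Q$ with the same normal fan as $P$. On
$\partial Q$ we have $d\lambda=p\,dY-y\,dz$ and $dy=\psi'\,dY$.

Let $s_0$ be the coordinate function $z$ on $Q$. Integration by parts, together
with $\psi+z\psi'=3z^2$ and~\eqref{eq:closing}, gives
\begin{align*}
\oint d\lambda&=\oint(\psi+z\psi')\,dY=6\int_Qz,\\
\oint z\,d\lambda&=\oint\bigl(z\psi+\tfrac12z^2\psi'\bigr)\,dY=\oint\bigl(2z^3-\tfrac12\bigr)\,dY=6\int_Qz^2,\\
\oint Y\,d\lambda&=\oint(\psi+z\psi')\,Y\,dY+\oint zy\,dY=6\int_QzY.
\end{align*}
Thus $s_0$ is the critical point, and hence the unique maximum, of
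$\cS(Q,\cdot)$. Moreover,
\[
\cS(Q,s_0)=3\int_Qz^2=\oint z^3\,dY=\oint\tfrac12z^2\psi'\,dY
=\oint\tfrac12z^2\,dy=\int_Pzz'=\cR(\xi_0).
\]

By~\eqref{eq:duality}, $\cR(\xi)\leq\cR(\xi_0)$ for $\xi\neq0$, with equality
only if $s_\xi=s_0$. In that case $\xi$ is a positive multiple of $\xi_0$ with
the same ratio $z_+/z_-$. This ratio increases strictly along rays, because
$\min_P\xi<0<\max_P\xi$, and so $\xi=\xi_0$. As $\xi\to0$ along a ray, $s_\xi$
tends to a constant function, which differs from $s_0$. Hence also
$\cR(0)<\cR(\xi_0)$.

\smallskip\noindent\textbf{Step 3.}
If $\xi_0=0$ is critical, then $P$ has its barycentre at the origin. Take
$Q=\frac13P$. Then $\int_{\partial Q}f\,d\lambda=6\int_Qf$ for affine $f$, so
$\cS(Q,\cdot)$ is maximal at $s_0=1$, with value $|P|/3=\cR(0)$. For $\xi\neq0$
the function $s_\xi$ is not constant, so~\eqref{eq:duality} gives
$\cR(\xi)<\cR(0)$.
\end{proof}

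\subsection{Del Pezzo orbifolds}

\begin{prop}\label{p:unique}
On a del Pezzo orbifold, $\cV$ has at most one critical point, and this is its
global minimum.
\end{prop}

\begin{proof}
The normalization of $\mu$ places the origin in the interior of $\mu(M)$. If
$\dim\T=0$ there is nothing to prove. If $\dim\T=2$, then $M$ is toric with
polygon $P=\mu(M)$, and $\cV$ is a positive multiple of $|P|-2\cR$.

If $\dim\T=1$, the Duistermaat--Heckman density $\ell$ is continuous and
piecewise affine on the interval $\mu(M)$~\cite{DH}. Its slope changes only at
interior critical values. The fixed points there are isolated, with weights
$w_1>0>w_2$ and local group $\Gamma$, and each changes the slope by a positive
multiple of $1/(|\Gamma|w_1w_2)<0$. So $\ell$ is concave, and
$P=\{(u,y):|y|\leq\ell(u)/2\}$ is a convex polygon. Now $\cV(\xi)$ is a positive
multiple of $|P|-2\cR(\xi,0)$. By the symmetry $y\mapsto-y$, a critical point
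of $\cV$ gives a critical point of $\cR$.

In both cases Proposition~\ref{p:polygon} applies.
\end{proof}

\section{The existence problem}\label{s:existence}

\subsection{Weighted K-stability}
View a del Pezzo orbifold $M$ as a klt log Fano pair $(X,D)$, where $D$ is the
branch divisor. Fix $\xi\in\tor$, with Killing field $K$, and let $V=-JK$. For a
$\T$-invariant potential $\phi$, write $\omega_\phi=\omega_0+dd^c\phi$ and
$p_\phi=\ip{\xi,\mu}+V\phi$. Then $(\omega_\varphi,p_\varphi)$ is a
$v$-soliton if and only if, after adding a constant to $\varphi$,
\begin{equation}\label{eq:MA}
v(p_\varphi)\,\omega_\varphi^2=e^{F_0-2\varphi}\,\omega_0^2.
\end{equation}
The left hand side extends to bounded invariant $\omega_0$-psh
functions~\cite{BWN}. A bounded solution is called a \emph{weak soliton}.

A $\T$-equivariant special test configuration for $(X,D)$ determines a
$\T$-invariant valuation $\nu$. Choose a basis $s_i$ of
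$H^0(X,-r(K_X+D))$ consisting of weight vectors and adapted to the filtration
defined by $\nu$. Let $\alpha_i$ be their weights, with the sign for which the
$\alpha_i/r$ are asymptotically distributed as $\mu$. The weighted Futaki
invariant of the test configuration is
\[
\beta(\nu)=A_{X,D}(\nu)-S(\nu),\qquad
S(\nu)=\lim_{r\to\infty}
\frac{\sum_iv(\ip{\xi,\alpha_i}/r)\,\nu(s_i)/r}{\sum_iv(\ip{\xi,\alpha_i}/r)},
\]
where $A_{X,D}$ is the log discrepancy. One says that $M$ is
\emph{K-polystable for the weight $v(\ip{\xi,\cdot})$} if $\beta\geq0$ on all
such test configurations, with equality only for products.

We use the following results, which hold for log Fano pairs and any smooth
positive weight.
\begin{enumerate}
\item[(A)] A weak soliton exists if and only if the pair is weighted
K-polystable. This is the theorem of Han and Li~\cite{HL} combined
with~\cite{BLXZ}; see~\cite{Li} for general weights.
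\item[(B)] Weak solitons are unique up to automorphisms commuting with
$\T$~\cite{BWN,HL}.
\item[(C)] The measure $v(p_\phi)\omega_\phi^2$ is continuous under uniform
convergence of $\phi$, and determines a bounded $\phi$ up to a
constant~\cite{BWN}.
\item[(D)] In the toric case, a weak soliton exists if and only
if~\eqref{eq:barycentre} holds. This is~\cite[Thm.~1.1]{BB}, which
extends~\cite{WZ}.
\end{enumerate}

\subsection{Orbifold regularity}
These results give solitons which are smooth on the regular part of $(X,D)$.
We need smoothness in uniformizing charts, so we adapt the regularity arguments
of~\cite[App.~B]{BBEGZ} and~\cite{HL}.

\begin{lemma}\label{l:regularity}
A weak soliton on a del Pezzo orbifold is a smooth orbifold K\"ahler metric.
\end{lemma}

\begin{proof}
All functions below are $\T$-invariant. Consider a smooth solution of
\begin{equation}\label{eq:CY}
v(p_\phi)\,\omega_\phi^2=e^{f-\chi}\omega_0^2,\qquad \sup\phi=0,
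\end{equation}
where $f$ and $\chi$ are smooth and $dd^c\chi\geq-A\omega_0$. Write
$\omega=\omega_\phi$, $p=p_\phi$ and $u=\tr_{\omega_0}\omega$. We claim that
$|\phi|$ and $u$ are bounded by a constant $C$ which depends only on $A$,
$\|\chi\|_{C^0}$, $\|f\|_{C^2}$ and the fixed data.

The extreme values of $p$ are attained at zeros of $K$, where $V\phi=0$. So $p$
and $V\phi$ are bounded. The same argument for the potential $\chi/(A+1)$
bounds $V\chi$. Thus $\omega^2/\omega_0^2$ is bounded above and below, and Yau's
Moser iteration bounds $\phi$.

Let $L=\tr_\omega dd^c+(\log v)'(p)\,V$. We have $dd^cp=\mathcal L_V\omega$, so
$\tr_{\omega_0}dd^cp=Vu+O(u)$. Also $|dp|_{\omega_0}^2\leq u\,|dp|_\omega^2$.
Since $A\omega_0+dd^c\chi\geq0$,
\[
u^{-1}\tr_{\omega_0}dd^c\chi\leq\tr_\omega dd^c\chi+A\tr_\omega\omega_0.
\]
Inserting these in the Aubin--Yau inequality
\[
\tr_\omega dd^c\log u\geq
u^{-1}\tr_{\omega_0}dd^c\log(\omega^2/\omega_0^2)-C\tr_\omega\omega_0
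\]
gives
\[
L(\log u+\chi)\geq-C\tr_\omega\omega_0-C|dp|_\omega^2-C.
\]
Differentiating~\eqref{eq:CY} along $V$ gives
$Lp=\operatorname{div}_{\omega_0}V+V(f-\chi)$, which is bounded. Hence
$L(p^2)\geq2|dp|^2_\omega-C$. Moreover $L\phi\leq C-\tr_\omega\omega_0$. For a
large constant $B$ we therefore have
\[
L(\log u+\chi+Bp^2-B\phi)\geq\tr_\omega\omega_0-C.
\]
At a maximum of the function in brackets, $\tr_\omega\omega_0$ is bounded, and
so is $u=(\omega^2/\omega_0^2)\tr_\omega\omega_0$. The claim follows.

As $dp=-\iota_K\omega$, the function $p$ is then uniformly Lipschitz. By Wang's
theorem~\cite{Wang}, a solution of a complex Monge--Amp\`ere equation with
bounded laplacian and positive H\"older right hand side is $C^{2,\alpha}$ for
some $\alpha>0$. Schauder estimates then give all higher derivatives, in terms
of those of $f$ and $\chi$. The linearization of the logarithm
of~\eqref{eq:CY} is the weighted laplacian $L$, which is invertible modulo
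constants on invariant functions. The continuity method thus solves~\eqref{eq:CY}
smoothly whenever its two sides have the same integral.

Now let $\varphi$ be a weak soliton. Regularize in uniformizing charts as
in~\cite{BK}, and average over $\T$. This gives uniformly bounded smooth
functions $\chi_j\to2\varphi$ in $L^1$, with $dd^c\chi_j\geq-A\omega_0$ for a
fixed $A$. Solve~\eqref{eq:CY} with $\chi=\chi_j$ and $f=F_0+c_j$, where the
normalizing constants $c_j$ tend to $0$. By the claim, a subsequence of the
solutions converges in $C^{1,\alpha}$ to a function with bounded laplacian.
By~(C), this function is $\varphi$ up to a constant. So $\varphi$ and
$p_\varphi$ are Lipschitz. Wang's theorem and Schauder estimates, applied
to~\eqref{eq:MA}, show that $\varphi$ is smooth.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:YTD}}
Suppose that $(h,J)$ is Hermitian with $\Ric(h)=3h$, and write $h=z^{-2}g$ with
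$c=1$. By~\eqref{eq:E2}, $c_1(M)>0$. Since $\Scal(g)=12z$, the metric $g$ is
extremal. By Calabi's theorem~\cite{Cal}, whose proof is the same on orbifolds,
its isometry group contains a maximal compact torus of $\Aut(M,J)$. After
applying an automorphism, we may assume that this torus is $\T$. The field $K$
commutes with $\T$, so it is generated by some $\xi\in\tor$.

Transport the associated soliton to $(M,J)$ by the $\T$-equivariant
diffeomorphism of Lemma~\ref{l:flow}. We may take it as the reference metric
$\omega_0$, and then $F_0=\log v(p)$. As $\int_Mp\,v(p)\,\omega_0^2=0$, we have
$p=\ip{\xi,\mu}$. The normalization of $\mu$ becomes
\[
\int_M\mu\,v(\ip{\xi,\mu})\,\omega_0^2=0.
\]
Since $\Theta'=-6v$, this says that $\xi$ is a critical point of $\cV$.
Proposition~\ref{p:unique} gives~(ii) and the uniqueness of $\xi$, and (A)
gives~(iii). The volume formula is Lemma~\ref{l:volume}. By
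Theorem~\ref{thm:main}, $h$ is K\"ahler if and only if $\xi=0$.

Conversely, assume (i)--(iii). By (A) and Lemma~\ref{l:regularity}, there is a
$v$-soliton on $(M,J)$. Theorem~\ref{thm:main} gives a Hermitian Einstein
metric for a complex structure diffeomorphic to $J$, and we pull it back.

Finally, two Hermitian metrics with $\Ric=3$ give, after applying
automorphisms, $\T$-invariant solitons on $(M,J)$ with the same $\xi$. These
are isomorphic by~(B). By the naturality in Theorem~\ref{thm:main}, the two
Hermitian structures are isomorphic. \qed

\section{Examples}\label{s:examples}

\subsection{Proof of Theorem~\ref{thm:toric}}
Here $\cV(\xi)=\frac{4\pi^2}3\int_P\Theta(\ip{\xi,x})\,dx$. At a minimum,
\eqref{eq:barycentre} holds. The first statement therefore follows from (D),
Lemma~\ref{l:regularity} and Theorems~\ref{thm:main} and~\ref{thm:YTD}.

The function $\Theta$ decreases from $1$ to $0$, and $\Theta(0)=1/3$. If
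$|\xi|\to\infty$ and $\xi/|\xi|\to e$, then $\int_P\Theta(\ip{\xi,x})\,dx$
tends to the area of $P\cap\{\ip{e,x}<0\}$. The area condition thus says that
$\liminf_{|\xi|\to\infty}\cV(\xi)\geq\cV(0)$. So the infimum is attained. The
metric is non-K\"ahler exactly when the barycentre of $P$ is not the origin.

For the last statement, take a regular $(b+2)$-gon centred at the origin. By
Gr\"unbaum's inequality, each line through the origin leaves at least $4/9$ of
its area on either side. Translate it slightly, and write it as
$\{\ip{u_j,x}+1\geq0\}$. The strict area condition and the nonvanishing of the
barycentre are open conditions on the $u_j$, and are invariant under a common
rescaling. For large $k$ there is a primitive lattice vector within $o(k)$ of
each $ku_j$. These vectors define a toric del Pezzo orbifold with isolated
singularities and $b_2=b$, satisfying both conditions. The orders of its local
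groups tend to infinity with $k$. \qed

\begin{ex}
The polygons of $\C P^2$ blown up in one and two points have areas $4$ and
$7/2$, and their barycentres are not the origin. Both contain the centrally
symmetric hexagon $\{|x_1|,|x_2|,|x_1+x_2|\leq1\}$, of area $3$. So each side
of a line through the origin has area at least $3/2$, and
Theorem~\ref{thm:toric} applies. We recover the existence
results of~\cite{Page,CLW} and the uniqueness result of~\cite{LeB12}.

As a numerical check, minimizing $\cV$ gives volumes of about $150.9$ and
$132.8$ in the normalization $\Ric(h)=h$. After division by $(2\pi e)^2$, these
agree with the known Gaussian densities $0.517$ and $0.455$ of the two
metrics~\cite{Hall}.
\end{ex}

\begin{rem}
The infimum is not always attained. On $\C P(1,1,2)$ the extremal metric is
Bochner-flat, and its scalar curvature vanishes at the singular
point~\cite{DG}. By Lemma~\ref{l:einstein}, this orbifold has no Hermitian
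Einstein metric of positive scalar curvature.
\end{rem}

\subsection{Proof of Theorem~\ref{thm:nontoric}}
The affine cone over $M_f$ has an isolated singularity. So $M_f$ is an
orbifold, smooth away from the two points with $y_0=y_1=0$, and
$-K_{M_f}=\mathcal O(2)$ is ample. Let $\T$ be the circle acting with weights
$(1,-1,0,0)$. It has $m+n+2$ fixed points, and so $b_2=m+n$.

The quotient map of $\T^\C$ is $[y_0:y_1]$, and its reducible fibres lie over
the $m+n\geq3$ roots of $f$. The identity component of the centralizer of $\T$
therefore acts trivially on $\C P^1$. Hence $\T$ is maximal, and the
isomorphism class of $M_f$ determines the roots of $f$ up to $PGL_2(\C)$.

The weight spaces of $H^0(\mathcal O(2r))$ are
\[
x_0^j\,\C[y_0,y_1]_{2r-mj}\qquad\text{and}\qquad
x_1^j\,\C[y_0,y_1]_{2r-nj},\qquad j\geq0.
\]
This linearization is the canonical one, as the equation and the volume form
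of $\C^4$ are both invariant. So the Duistermaat--Heckman measure is
$4\pi^2\ell(u)\,du$, where
\[
\ell(u)=2-mu_+-nu_-,\qquad -2/n\leq u\leq2/m,\qquad u_\pm=\max(\pm u,0).
\]

\smallskip\noindent\emph{The critical point.}
Take $\ip{\xi,u}=-tu$ with $t=(m^3-n^3)/(2mn)>0$. Since $\psi(m/n)=2t/n$ and
$\psi(n/m)=-2t/m$, the values of $z$ at $u=-2/n$, $0$, $2/m$ are $m/n$, $1$,
$n/m$. For any function $G(p)$,
\[
t^2\int G''(-tu)\,\ell(u)\,du=n\,G(2t/n)-(m+n)\,G(0)+m\,G(-2t/m).
\]
For $G=z$ the right hand side vanishes. As $z''=-2pv$, we conclude that $\xi$
is critical, and hence minimizes $\cV$. For $G=\frac12z^{-2}-2z$ we have
$G''=\Theta$, and we obtain
\[
\int\Theta(-tu)\,\ell(u)\,du=\frac{2(m+n)}{m^2+mn+n^2}.
\]
This gives the stated value of $\cV(\xi)$.

\smallskip\noindent\emph{Stability.}
As in~\cite{IS}, we use the quotient curve. A $\T$-invariant valuation is
determined by its restriction to $\C(y_0/y_1)$ and its value on $x_0/y_1^m$.
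Twisting by $\tor$ changes only the latter. It changes $\beta$ by the weighted
Futaki invariant of the twisting vector~\cite{HL}, which is zero because $\xi$
is critical. Valuations with trivial restriction give product configurations,
with $\beta=0$. Any other invariant valuation is, up to twisting and scaling,
of the form $\ord_E$, where $E$ is a chosen component of the fibre over a
point of $\C P^1$. After a linear change of variables this point is
$y_0=0$. We have $A(\ord_E)=1$.

Let $\mathbb E$ denote the mean for the probability measure proportional to
$v(-tu)\ell(u)\,du$. Criticality gives $\mathbb E[u]=0$, so
$\kappa:=\mathbb E[u_+]=\mathbb E[u_-]$ is positive. The mean order of
vanishing at $y_0=0$ of the monomials of degree $d$ in $y_0,y_1$ is $d/2$. If
$y_0=0$ is not a root of $f$, then $E=\{y_0=0\}$ and
\[
S(\ord_E)=\mathbb E[\ell/2]=1-\tfrac12(m+n)\kappa.
\]
If it is a root, take $E=\{y_0=x_0=0\}$. Then $\ord_Ey_0=\ord_Ex_0=1$ and
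$\ord_Ex_1=0$, so
\[
S(\ord_E)=\mathbb E[\ell/2+u_+]=1-\tfrac12(m+n-2)\kappa.
\]
In both cases $\beta(\ord_E)\geq\kappa/2>0$. Thus $M_f$ is weighted
K-polystable, and Theorem~\ref{thm:YTD} gives the metric $h$. It is not
K\"ahler, because $\xi\neq0$.

\smallskip\noindent\emph{Symmetries and moduli.}
Since $\Scal(g)>0$, the K\"ahler form spans the simple eigenspace of the
self-dual Weyl tensor. So $h$ and the orientation determine $J$ up to sign. It
follows that the identity component of the isometry group is holomorphic, and
hence has rank one. It also follows that each isometry class of metrics arises
from only finitely many configurations of roots modulo $PGL_2(\C)$. These
configurations have $m+n-3$ complex moduli. \qed

\end{document}
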